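# Equidistribution of spin without short character sums, and the class groups of $\mathbf Q(N^{1/5})$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that the spin of prime ideals is equidistributed, with a power-saving error term. The result holds for every number field, every automorphism of order at least $3$, and every power residue symbol. Friedlander, Iwaniec, Mazur and Rubin proved their spin theorem for cubic fields, and needed a conjecture on short character sums in higher degree. We deduce that the class group of $\mathbf Q(N^{1/5})$ has $5$-rank $1,2,3$ for proportions $4/5,\ 4/25,\ 1/25$ of the primes $N\equiv1\pmod 5$, as Schaefer and Stubley predicted. We also deduce that Mazur's $5$-adic Eisenstein Hecke algebra has rank one for $4/5$ of these primes.

## 1. Introduction

### 1.1. Class groups and the Eisenstein ideal

Let $p\ge5$ and $N\equiv1\pmod p$ be primes. Let $r_p(N)$ be the $p$-rank of the class group of $\mathbf Q(N^{1/p})$. Let $e_p(N)$ be the $\mathbf Z_p$-rank of the Eisenstein completion of the cuspidal Hecke algebra of weight $2$ and level $\Gamma_0(N)$. Both numbers are at least $1$.

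Mazur [Maz] asked what can be said about $e_p(N)$. Merel [Me] proved that $e_p(N)\ge2$ if and only if
$$C_N=\prod_{k=1}^{(N-1)/2}k^k$$
is a $p$th power modulo $N$. Calegari and Emerton [CE] proved that this condition implies $r_p(N)\ge2$. For $p=5$, Schaefer and Stubley [SS, Theorem 1.1.3 and §5.2] proved that $r_5(N)\le3$ and that
$$\begin{aligned}r_5(N)\ge2&\iff C_N\text{ is a fifth power mod }N,\\ r_5(N)=3&\iff C_N\text{ and }\tfrac{\sqrt5-1}2\text{ are both fifth powers mod }N.\end{aligned}\tag{1}$$
Further criteria appear in [Le], [WWE] and [LMP].

These criteria do not say how often each case occurs. Wake and Wang-Erickson [WWE] gave a heuristic predicting that $e_p(N)=1$ with density $1-1/p$. Schaefer and Stubley [SS, Appendix A] made predictions for $p=5$ and $p=7$, supported by extensive computation. I know of no earlier proof, for any $p\ge5$, that $e_p(N)=1$ infinitely often, or that $e_p(N)\ge2$ infinitely often.

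**Theorem A.** *Take densities relative to the primes $N\equiv1\pmod p$.*

1. *The rank $r_5(N)$ equals $1,2,3$ with densities $4/5,\ 4/25,\ 1/25$ respectively.*
2. *There is $\eta>0$ such that*
$$\#\{N\le x:\ N\equiv1 \ (\mathrm{mod}\ 5),\ e_5(N)=1\}=\tfrac45\,\pi(x;5,1)+O(x^{1-\eta}).$$
3. *For $p=7$, the Selmer groups $H^1_\Sigma(\mathbf F_7(-3))$ and $H^1_\Sigma(\mathbf F_7(-2))$ of [SS] are nonzero with densities $1/7$ and $1/49$ respectively. In particular, $r_7(N)\ge2$ on a set of lower density at least $1/7$.*

### 1.2. The main theorem

Theorem A follows from a general result. Let $K\subset\mathbf C$ be a number field of degree $n$, with ring of integers $\mathcal O$. Suppose that $K$ contains the $m$th roots of unity, where $m\ge2$. Let $\sigma$ be an automorphism of $K$. We do not assume that $K/\mathbf Q$ is Galois. The *spin* of an element $\alpha\in\mathcal O$ coprime to $m$ is the $m$th power residue symbol
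$$[\alpha]=\left(\frac{\sigma\alpha}{\alpha}\right).$$

A *weight of level $q$* is a function $g:\mathcal O\to\mathbf C$ with three properties:

- $|g|\le1$;
- $g(\alpha)=0$ unless $\alpha$ is coprime to $m$;
- $g(\alpha)$ depends only on $\alpha\bmod q$ and on the signs of $\alpha$ at the real places.

For such $g$, the product $g(\alpha)[\alpha]$ is invariant under a torsion-free subgroup $U\subset\mathcal O^\times$ of finite index. Indeed, we may take $U$ to consist of totally positive $m$th powers of units congruent to $1$ modulo $q$. For a nonzero ideal $\mathfrak a$, let $\operatorname{spin}_g(\mathfrak a)$ be the mean of $g(\alpha)[\alpha]$ over the generators $\alpha$ of $\mathfrak a$ modulo $U$. Put $\operatorname{spin}_g(\mathfrak a)=0$ if $\mathfrak a$ is not principal.

**Theorem B.** *Suppose that $\sigma$ has order at least $3$. There is $\eta>0$, depending only on $n$, such that for every weight $g$*
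$$\sum_{\operatorname{Nm}\mathfrak p\le x}\operatorname{spin}_g(\mathfrak p)\ll_{K,g}x^{1-\eta}.$$
*The same bound holds with $[\alpha]$ replaced by $[\alpha]^j$, for any positive integer $j$ not divisible by $m$.*

The last sentence follows from the first assertion. The power $[\alpha]^j$ is the spin for the residue symbol of order $m/\gcd(m,j)$, under a suitable embedding of $K$ in $\mathbf C$.

**Previous results.** Friedlander, Iwaniec, Mazur and Rubin [FIMR] introduced spin. They proved this estimate when $m=2$, the field $K$ is totally real and cyclic with every totally positive unit a square, and $\sigma$ generates $\operatorname{Gal}(K/\mathbf Q)$. Their proof assumes *Conjecture $C_n$*: a power saving in character sums modulo $q$ over arbitrary intervals of length $q^{1/n}$. Burgess's bound [Bu] gives $C_3$, and the conjecture is open for every $n\ge4$. They also showed that the estimate can fail when $\sigma$ has order $2$.

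Later work of Koymans and Milovic [KM1, KM2] and of Fischer and Uttenthal [FU] assumes conjectures of the same kind. Some special spin symbols have been treated unconditionally, for example in [Ko] and [KU]. Theorem A needs $n=4$ and $n=6$, both outside the range of Burgess's bound.

**Corollary C.** *The following hold unconditionally, with some power saving.*

1. *Theorems 1.1 and 1.2 of [FIMR], in every degree $n\ge3$.*
2. *Theorem 1 of [KM1], on the spin attached to an automorphism of order $4$ of $\mathbf Q(\zeta_8,\sqrt{1+i})$.*

*Proof.* For (1), apply Theorem B to $\sigma^{-1}$ with $m=2$. Take $g$ to be the indicator function of the totally positive odd elements in the given residue class. Then $\operatorname{spin}_g(\mathfrak p)$ is a fixed positive multiple of the spin of [FIMR] when $\mathfrak p$ has such a generator, and is zero otherwise. For (2), the sequence in [KM1] is by definition a constant multiple of some $\operatorname{spin}_g$. ∎

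The consequences that Koymans and Milovic draw from their Theorem 1 therefore hold unconditionally. One is that the primes $\ell$ for which $x^2-2\ell y^2=-1$ is soluble have upper density at most $11/32$. Their result on the $16$-rank for $\mathbf Q(\sqrt{-\ell})$ had already been made unconditional by Koymans [Ko].

**What is not proved.** Theorem B concerns one automorphism at a time. It does not give the joint distribution of several spins, studied conditionally in [KM2]. For $p\ge7$, Merel's number involves several spins, and its distribution is not determined here.

### 1.3. The method

As in [FIMR], a sieve reduces Theorem B to a linear estimate and a bilinear estimate. The difficulty is the linear estimate, which asks for cancellation in $\sum[\alpha]$ over a box of side $X$. On a line $\alpha+\mathbf Z$, the spin is essentially a shifted Dirichlet character modulo $\operatorname{Nm}(\sigma\alpha-\alpha)$. This modulus has size about $X^n$, while the line has only about $X$ points. Conjecture $C_n$ is used to get cancellation on almost every line.

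We prove cancellation only on a sparse set of lines, and show that this is enough. There are three steps.

1. If the modulus has a large divisor made of moderately small primes, the $q$-analogue of van der Corput's method gives cancellation on the line. This method is due to Heath-Brown [HB] and to Graham and Ringrose [GR].
2. A lattice point count shows that such lines have proportion at least $(\log X)^{-O(1)}$ and are well distributed in arithmetic progressions. Similar counts occur in work on incomplete norm forms, such as [May].
3. We vary the *direction* of the line. After averaging over many small directions, the good lines sample the whole box evenly, with a power-saving error.

The third step allows us to ignore the lines on which no character sum estimate is available.

## 2. Preliminaries

Implied constants may depend on $K$ and on fixed auxiliary choices. We write $\mathbb E$ for an average and $e(x)=e^{2\pi ix}$. We identify $\mathcal O$ with $\mathbf Z^n$ using a fixed basis. We write $|\cdot|$ for the sup norm and $\|\cdot\|$ for the distance to the nearest integer vector. Thus $|\alpha\beta|\ll|\alpha||\beta|$, $|\sigma\alpha|\ll|\alpha|$ and $\operatorname{Nm}\alpha\ll|\alpha|^n$.

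We use three standard facts.

**(G1)** In a fixed number field of degree $s$, a nonzero ideal $\mathfrak r$ has a $\mathbf Z$-basis of size $O((\operatorname{Nm}\mathfrak r)^{1/s})$. If $\mathfrak r$ is principal, it has a generator of that size.

**(G2)** If a sublattice of $\mathbf Z^n$ contains $n$ independent vectors of size at most $\lambda$, each of its cosets contains a vector of size at most $n\lambda$.

**(G3)** A subspace of $\mathbf R^n$ of dimension $j$ contains at most $(2R+1)^j$ integer vectors of size at most $R$.

Let $\Sigma$ be a finite set of places of $K$ containing those dividing $m\infty$. For nonzero $x,y$ integral outside $\Sigma$, put
$$\left(\frac xy\right)_\Sigma=\prod_{\mathfrak p\notin\Sigma,\ \mathfrak p\mid y}\left(\frac x{\mathfrak p}\right)^{v_{\mathfrak p}(y)},$$
where $(x/\mathfrak p)=0$ if $\mathfrak p\mid x$. We omit $\Sigma$ when it consists exactly of the places dividing $m\infty$. Hilbert reciprocity [Ne, VI.8] gives
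$$\left(\frac xy\right)_\Sigma=\rho_\Sigma(x,y)\left(\frac yx\right)_\Sigma.\tag{2}$$
Here $\rho_\Sigma(x,y)$ is an $m$th root of unity depending only on the classes of $x$ and $y$ in $\prod_{v\in\Sigma}K_v^\times/K_v^{\times m}$. By Hensel's lemma, if $y\in\mathcal O$ is coprime to $m$, its classes at the places dividing $m\infty$ depend only on $y\bmod m^3$ and its signs.

We also have $\tau\bigl((x/\mathfrak p)\bigr)=(\tau x/\tau\mathfrak p)$ for every automorphism $\tau$ of $K$.

Finally we use Weil's bound [Sch, Chapter II]. Let $\chi$ be a nontrivial multiplicative character of a finite field $\mathbf F$, and let $\psi$ be any additive character. If $G\in\mathbf F[t]$ has at most $D$ distinct roots, at least one of them simple, then
$$\Bigl|\sum_{t\in\mathbf F}\chi(G(t))\psi(t)\Bigr|\le D\,|\mathbf F|^{1/2}.\tag{3}$$

## 3. Character sums with a factorable modulus

Let $k$ be a fixed number field of degree $s$. Let $\mathfrak o$ be its ring of integers, with $\mathbf Z$-basis $\omega_1=1,\omega_2,\dots,\omega_s$. For a positive integer $T$, put
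$$B=\Bigl\{\sum_i t_i\omega_i:\ t_i\in\mathbf Z,\ 0\le t_i<T\Bigr\}.$$

**Lemma 1.** *Let $X$ be large, let $X^{0.9}\le T\le X$, and fix $l\ge1$. Let $\mathfrak q$ be a prime of $\mathfrak o$ with $X^{0.4s}\le\operatorname{Nm}\mathfrak q\le X^{1.1s}$, and let $\chi$ be a nontrivial multiplicative character modulo $\mathfrak q$. For $1\le j\le l$, let $\psi_j:\mathfrak o\to\mathbf C$ be bounded by $1$ and periodic modulo an ideal $\mathfrak r_j$, where $\mathfrak q\nmid\mathfrak r_j$ and $\operatorname{Nm}\mathfrak r_j\le X^{0.6s}$. Then, uniformly in $b\in\mathfrak o$,*
$$\mathbb E_{t\in B}\ \chi(t+b)\prod_{j=1}^l\psi_j(t)\ll X^{-2^{-l}/10}.$$

*Proof.* By (G1), choose $h_j\in\mathfrak r_j\setminus\mathfrak q$ of size $O(X^{0.6})$. Put $W=\lfloor X^{0.1}\rfloor$. For $u\in\{1,\dots,W\}^l$, shifting $t$ by $\sum_ju_jh_j$ changes the average by $O(X^{0.7}/T)=O(X^{-0.2})$. So it suffices to bound
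$$S=\mathbb E_{t\in B}\,\mathbb E_u\ \chi\Bigl(t+b+\sum_iu_ih_i\Bigr)\prod_j\psi_j\Bigl(t+\sum_iu_ih_i\Bigr).$$

The factor involving $\psi_j$ does not depend on $u_j$. Apply the Cauchy–Schwarz inequality $l$ times, the $j$th time duplicating $u_j$ and removing $\psi_j$. This gives
$$|S|^{2^l}\le\mathbb E_{u^0,u^1}\,\mathbb E_{t\in B}\,\Phi(t),\qquad \Phi(t)=\prod_{\epsilon\in\{0,1\}^l}\chi_\epsilon(t+b_\epsilon).$$
Here $b_\epsilon=b+\sum_ju_j^{\epsilon_j}h_j$, and $\chi_\epsilon$ is $\chi$ or $\bar\chi$ according as $\sum_j\epsilon_j$ is even or odd.

The characteristic of $\mathfrak o/\mathfrak q$ is at least $X^{0.4}>W$. Hence, if $\epsilon_j=1$ and the other variables are fixed, at most one value of $u_j^1$ gives $b_\epsilon\equiv b_0\pmod{\mathfrak q}$. So, apart from a proportion $O(1/W)$ of the pairs $(u^0,u^1)$, the class of $b_0$ differs from that of every other $b_\epsilon$.

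For these pairs, $\Phi(t)=\chi(G(t))$ for a polynomial $G$ with a simple root and at most $2^l$ distinct roots. Put $R=(\operatorname{Nm}\mathfrak q)^{1/s}$. By (3), every normalized Fourier coefficient of $\Phi$ on $\mathfrak o/\mathfrak q$ is $O(R^{-s/2})$.

The additive characters of $\mathfrak o/\mathfrak q$ correspond to points $y\in(\mathbf R/\mathbf Z)^s$. These points are separated by $\gg1/R$, because $\mathfrak q$ has a basis of size $O(R)$. Summing geometric series gives
$$\mathbb E_{t\in B}\,\Phi(t)\ll\frac{R^{-s/2}}{T^s}\sum_y\prod_{i=1}^s\min\bigl(T,\|y_i\|^{-1}\bigr)\ll R^{-s/2}\Bigl(1+\frac{R\log R}T\Bigr)^s.$$
Since $X^{0.4}\le R\le X^{1.1}$ and $T\ge X^{0.9}$, this is $O(X^{-0.2})$. Therefore $|S|^{2^l}\ll X^{-0.1}$. ∎

## 4. The linear estimate

From now on $\sigma$ has order $d\ge3$.

**Proposition 2.** *Let $\mathcal F\subset\mathbf R^n$ be a bounded set whose boundary is covered by finitely many Lipschitz images of $[0,1]^{n-1}$. There is $\eta_1\in(0,1/4)$, depending only on $n$, such that*
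$$\sum_{\alpha\in\mathcal O\cap X\mathcal F}g(\alpha)[\alpha]\ll_{\mathcal F}X^{n-\eta_1},$$
*uniformly over all weights $g$ of level $q\le X^{1/4}$.*

We may assume that $\mathcal F\subset[-1,1]^n$ and that $X$ is large.

### 4.1. Parameters, directions and divisors

Let $k$ be the fixed field of $\sigma$, with ring of integers $\mathfrak o$ and degree $s=n/d$. Put
$$r=n-s,\qquad J=2(d-1),\qquad\kappa=\frac1{20d},$$
$$Y=X^{1-\kappa},\qquad P=Y^{s/2},\qquad H=X^{\kappa/(2(n+2)^2)},\qquad T=\lfloor X/H^2\rfloor.$$
These choices give
$$P^J=Y^r,\quad r\ge2s,\quad r\kappa<\frac s{20},\quad H^n\le X^{\kappa/16},\quad X^{0.4s}\le P<2P\le X^{0.6s},\quad T\ge X^{0.9}.$$
Let $B\subset\mathfrak o$ be the box of side $T$ from §3, and put $\mathcal B=\{\alpha\in\mathcal O:|\alpha|\le2X\}$.

**Directions.** For each principal prime ideal of $\mathcal O$ with norm in $(H^n,2H^n]$, choose a generator $\gamma$ with $|\gamma|\ll H$. Let $\Gamma$ be the set of these generators. The prime ideal theorem for the principal class gives $|\Gamma|\gg H^n/\log X$. For $\gamma\in\Gamma$ put
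$$\delta_\gamma(\alpha)=\gamma\,\sigma(\alpha)-\sigma(\gamma)\,\alpha.$$
This map is $\mathfrak o$-linear, and it is constant on each "line" $\alpha+\gamma\mathfrak o$. It vanishes exactly when $\alpha\in\gamma k$.

**Divisors.** Let $\mathcal D_0$ be the set of products $\mathfrak d=\mathfrak p_1\cdots\mathfrak p_J$ of primes of $\mathcal O$ whose norms are distinct rational primes in $(P,2P]$. Then
$$Y^r<\operatorname{Nm}\mathfrak d\le2^JY^r,\qquad|\mathcal D_0|\gg Y^r(\log X)^{-J}.$$
Each $\mathfrak p_i$ is unramified and of degree one, so $\sigma\mathfrak p_i\ne\mathfrak p_i$. Hence $\mathfrak d$ is coprime to $\sigma^{-1}\mathfrak d$. A nonzero element of $\mathcal O$ of size at most $X^2$ has $O(1)$ prime factors of norm exceeding $P$. It therefore has $O(1)$ divisors in $\mathcal D_0$.

The lattice $V=(\sigma-1)\mathcal O$ has rank $r$. Let $\mathcal D$ consist of those $\mathfrak d\in\mathcal D_0$ for which $V\cap\mathfrak d$ has no nonzero vector of size less than $YX^{-\kappa/(2r)}$. By (G3), $V$ has $O(Y^rX^{-\kappa/2})$ such vectors. Each of them excludes $O(1)$ ideals. Therefore
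$$|\mathcal D|\gg Y^r(\log X)^{-J}.$$

For $\alpha\in\mathcal B$ define
$$w_\gamma(\alpha)=\mathbf 1_{\delta_\gamma(\alpha)\ne0}\ \mathbb E_{\mathfrak d\in\mathcal D}\ \operatorname{Nm}\mathfrak d\cdot\mathbf 1_{\mathfrak d\mid\delta_\gamma(\alpha)}.$$
The divisor bound above gives
$$0\le w_\gamma(\alpha)\ll(\log X)^J.\tag{4}$$

### 4.2. Cancellation on the support of $w_\gamma$

**Lemma 3.** *Let $\gamma\in\Gamma$ and $\alpha\in\mathcal B$, with $\gamma\nmid\alpha$ and $w_\gamma(\alpha)\ne0$. Suppose that the elements $\alpha_t=\alpha+\gamma t$, for $t\in B$, all have the same signs at the real places. Then*
$$\mathbb E_{t\in B}\ g(\alpha_t)[\alpha_t]\ll X^{-c},\qquad c=2^{-4d-1}/10.$$

*Proof.* Put $\delta=\delta_\gamma(\alpha)$. It is nonzero and divisible by some $\mathfrak d\in\mathcal D$.

*Step 1: reciprocity.* We have $\gamma\,\sigma(\alpha_t)\equiv\delta\pmod{\alpha_t}$, and $\gamma$ is coprime to $\alpha_t$. If $\alpha_t$ is coprime to $m$, then (2) gives
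$$[\alpha_t]=\left(\frac{\gamma^{m-1}\delta}{\alpha_t}\right)=\rho(\gamma^{m-1}\delta,\alpha_t)\left(\frac\alpha\gamma\right)^{m-1}\left(\frac{\alpha_t}\delta\right).$$
Let $\mathfrak N=N_{K/k}(\delta)\mathfrak o$. Group the primes dividing $\delta$ according to the prime of $\mathfrak o$ below them. For $t\in B$ we obtain
$$g(\alpha_t)[\alpha_t]=\psi_0(t)\prod_{\mathfrak q\mid\mathfrak N}\psi_{\mathfrak q}(t),\qquad\psi_{\mathfrak q}(t)=\prod_{\mathfrak p\mid\mathfrak q,\ \mathfrak p\mid\delta,\ \mathfrak p\nmid m}\left(\frac{\alpha+\gamma t}{\mathfrak p}\right)^{v_{\mathfrak p}(\delta)}.\tag{5}$$
The function $\psi_{\mathfrak q}$ is periodic modulo $\mathfrak q$. Since the signs are fixed, $\psi_0$ is the restriction to $B$ of a function bounded by $1$ and periodic modulo $m^3q\,\mathfrak o$.

*Step 2: a prime dividing $\mathfrak N$ exactly once.* Write $\mathfrak N=\mathfrak d_0\mathfrak c$, where $\mathfrak d_0=N_{K/k}\mathfrak d$. The ideal $\mathfrak d_0$ is squarefree, and its prime factors have norms in $(P,2P]$. Since $|\delta|\ll HX$, we have $\operatorname{Nm}\mathfrak c\ll H^nX^{s+r\kappa}$. Thus, for large $X$,
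$$\operatorname{Nm}\mathfrak c\le X^{1.1s},\qquad\operatorname{Nm}\mathfrak N\le X^{(d+0.1)s}.$$

If $\mathfrak c$ has a prime factor of norm exceeding $X^{0.6s}$, call it $\mathfrak q_0$. It is the only such factor, it divides $\mathfrak c$ once, and it does not divide $\mathfrak d_0$.

Otherwise, let $\mathfrak q_0$ be a prime dividing $\mathfrak d_0$ but not $\mathfrak c$. One exists because $\mathfrak d_0$ is squarefree and $\operatorname{Nm}\mathfrak d_0>Y^{2s}>\operatorname{Nm}\mathfrak c$. This inequality uses $d\ge3$.

In both cases $\mathfrak q_0$ divides $\mathfrak N$ exactly once, and $X^{0.4s}\le\operatorname{Nm}\mathfrak q_0\le X^{1.1s}$. Every other prime factor of $\mathfrak N$ has norm at most $X^{0.6s}$.

It follows that exactly one prime $\mathfrak p_0$ above $\mathfrak q_0$ divides $\delta$. Moreover $v_{\mathfrak p_0}(\delta)=1$ and $\mathcal O/\mathfrak p_0=\mathfrak o/\mathfrak q_0$. The residue characteristic is at least $X^{0.4}$, so it divides neither $m^3q$ nor $\operatorname{Nm}\gamma$. Choose $b\in\mathfrak o$ with $\gamma b\equiv\alpha\pmod{\mathfrak p_0}$. Then
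$$\psi_{\mathfrak q_0}(t)=\left(\frac\gamma{\mathfrak p_0}\right)\chi(t+b),$$
where $\chi$ is a character of order $m$ modulo $\mathfrak q_0$.

*Step 3: grouping the other primes.* Start with one block for each prime $\mathfrak q\mid\mathfrak N$ other than $\mathfrak q_0$. Whenever two blocks both have norm at most $X^{0.3s}$, merge them. At the end, every block has norm at most $X^{0.6s}$, and all but at most one have norm exceeding $X^{0.3s}$. So there are at most $1+(d+0.1)/0.3\le4d$ blocks.

Including $\psi_0$, we can now apply Lemma 1 to (5) with $l\le4d+1$. ∎

### 4.3. Distribution of $w_\gamma$

**Lemma 4.** *For $\gamma\in\Gamma$ and $\mathfrak d\in\mathcal D$, the lattice*
$$L=\{\alpha\in\mathcal O:\delta_\gamma(\alpha)\in\mathfrak d\}$$
*has index $\operatorname{Nm}\mathfrak d$ in $\mathcal O$. It contains $n$ independent vectors of size $O(\lambda)$, where $\lambda=HX^{1-\kappa/2}$.*

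*Proof.* For $\alpha\in\mathfrak d$ we have $\delta_\gamma(\alpha)\equiv\gamma\,\sigma\alpha\pmod{\mathfrak d}$. Such an $\alpha$ can be prescribed arbitrarily modulo $\sigma^{-1}\mathfrak d$. Also $\gamma$ is invertible modulo $\mathfrak d$, since $\operatorname{Nm}\gamma<P$. Hence $\delta_\gamma$ maps $\mathcal O$ onto $\mathcal O/\mathfrak d$, which gives the index.

The lattice $V\cap\mathfrak d$ has index $O(Y^r)$ in $V$, and its first minimum is at least $YX^{-\kappa/(2r)}$. By Minkowski's second theorem, its last minimum is
$$\ll\frac{Y^r}{(YX^{-\kappa/(2r)})^{r-1}}\le X^{1-\kappa/2}.$$
Lift $r$ independent vectors of this size through a fixed linear section of $\sigma-1:\mathcal O\to V$. Adjoin a basis of the kernel $\mathfrak o$. We obtain $n$ independent elements $\theta$ of size $O(X^{1-\kappa/2})$ with $\sigma\theta-\theta\in\mathfrak d$. Since $\delta_\gamma(\gamma\theta)=\gamma\,\sigma(\gamma)(\sigma\theta-\theta)$, the elements $\gamma\theta$ lie in $L$. ∎

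For a finitely supported function $f$ on $\mathcal O=\mathbf Z^n$ and $\xi\in(\mathbf R/\mathbf Z)^n$, write $\hat f(\xi)=\sum_\alpha f(\alpha)e(\xi\cdot\alpha)$. Let $C$ be a sufficiently large constant, and define the major arcs
$$\mathfrak M=\bigl\{\xi:\ \|a\xi\|\le CH^{n+2}/X\text{ for some integer }1\le a\le CH^n\bigr\}.$$
Their measure is $O(H^{n(n+3)}X^{-n})$. Let $u_\gamma$ equal $w_\gamma-1$ on $\mathcal B$ and zero elsewhere.

**Lemma 5.** *For $\gamma\in\Gamma$ and $\xi\in\mathfrak M$, we have $\hat u_\gamma(\xi)\ll H^{n+3}X^{n-\kappa/2}$.*

*Proof.* Let $a$ be as in the definition of $\mathfrak M$. Fix $\mathfrak d\in\mathcal D$, and let $L$ be as in Lemma 4. By (G2), choose representatives $v$ for $\mathcal O/L$ with $|v|\ll\lambda$. Since $a<P$, the integer $a$ is coprime to the index of $L$. So the vectors $av$ also represent $\mathcal O/L$.

For $\beta\in\mathcal O$, let $v_\beta$ be the representative with $\beta-av_\beta\in L$. Then
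$$\operatorname{Nm}\mathfrak d\sum_{\alpha\in L\cap\mathcal B}e(\xi\cdot\alpha)=\sum_{\beta\in\mathcal O}\mathbf 1_{\mathcal B}(\beta-av_\beta)\,e(\xi\cdot\beta)\,e(-a\xi\cdot v_\beta).$$
The last factor is $1+O(\lambda\|a\xi\|)$. The indicator equals $\mathbf 1_{\mathcal B}(\beta)$ except at $O(a\lambda X^{n-1})$ points near the boundary of $\mathcal B$. So the right side equals
$$\sum_{\beta\in\mathcal B}e(\xi\cdot\beta)+O(H^{n+3}X^{n-\kappa/2}).$$

Now average over $\mathfrak d$. It remains to remove the $\alpha$ with $\delta_\gamma(\alpha)=0$. By (G3) there are $O(X^s)$ of these, and they contribute $O(X^sY^r)=O(X^{n-r\kappa})$. ∎

### 4.4. Averaging over directions

Put $\Theta_\gamma(\xi)=\mathbb E_{t\in B}\,e(-\xi\cdot(\gamma t))$.

**Lemma 6.** *For $\xi\notin\mathfrak M$, we have $\mathbb E_{\gamma\in\Gamma}|\Theta_\gamma(\xi)|^2\ll H^{-1}\log X$.*

*Proof.* Summing over the coordinate $t_1$ gives
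$$|\Theta_\gamma(\xi)|\le\min\bigl(1,(T\|\xi\cdot\gamma\|)^{-1}\bigr).$$
So the $\gamma$ with $\|\xi\cdot\gamma\|>H/T$ contribute at most $H^{-2}$.

Suppose that $n$ linearly independent elements of $\Gamma$ satisfy $\|\xi\cdot\gamma\|\le H/T$. Let $A$ be the integer matrix with these rows, so that $\|A\xi\|\le H/T$. Multiplying by the adjugate of $A$ gives
$$\|(\det A)\xi\|\ll H^n/T\ll H^{n+2}/X,\qquad1\le|\det A|\ll H^n.$$
If $C$ is large enough, this contradicts $\xi\notin\mathfrak M$.

The remaining $\gamma$ therefore lie in a hyperplane. By (G3) there are $O(H^{n-1})$ of them, while $|\Gamma|\gg H^n/\log X$. ∎

### 4.5. Proof of Proposition 2

Let $f(\alpha)=g(\alpha)[\alpha]\mathbf 1_{X\mathcal F}(\alpha)$, and let
$$f_\gamma(\alpha)=\mathbb E_{t\in B}\,f(\alpha+\gamma t).$$
Since $|\gamma t|\ll X/H$, the function $f_\gamma$ is supported in $\mathcal B$. It has the same sum as $f$, and $\hat f_\gamma=\hat f\,\Theta_\gamma$. Therefore
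$$\sum_\alpha f(\alpha)=\mathbb E_{\gamma\in\Gamma}\sum_{\alpha\in\mathcal B}f_\gamma(\alpha)w_\gamma(\alpha)-\mathbb E_{\gamma\in\Gamma}\sum_\alpha f_\gamma(\alpha)u_\gamma(\alpha).\tag{6}$$

*The first term.* Fix $\gamma$. Discard those $\alpha\in\mathcal B$ that are divisible by $\gamma$. Discard also those within distance $O(X/H)$ of the boundary of $X\mathcal F$, or of the kernel of a real embedding $K\otimes\mathbf R\to\mathbf R$. By (G1) and the Lipschitz hypothesis, we have discarded $O(X^n/H)$ points.

For any other $\alpha$, the points $\alpha+\gamma t$ have constant signs, and they lie either all inside or all outside $X\mathcal F$. If $w_\gamma(\alpha)\ne0$, Lemma 3 then gives $f_\gamma(\alpha)\ll X^{-c}$. By (4), the first term of (6) is
$$\ll X^n(\log X)^J\,(H^{-1}+X^{-c}).$$

*The second term.* By Parseval's identity, its absolute value is at most
$$\mathbb E_\gamma\int|\hat f(\xi)|\,|\Theta_\gamma(\xi)|\,|\hat u_\gamma(\xi)|\,d\xi.$$
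On $\mathfrak M$ we use $\hat f\ll X^n$ and Lemma 5. Since $X^{\kappa/2}=H^{(n+2)^2}$, the contribution of $\mathfrak M$ is
$$\ll H^{n(n+3)}X^{-n}\cdot X^n\cdot H^{n+3}X^{n-\kappa/2}=X^n/H.$$
On the complement we use the Cauchy–Schwarz inequality, Lemma 6, Parseval's identity and (4). The contribution is at most
$$\Bigl(\int_{\xi\notin\mathfrak M}|\hat f|^2\,\mathbb E_\gamma|\Theta_\gamma|^2\Bigr)^{1/2}\Bigl(\mathbb E_\gamma\int|\hat u_\gamma|^2\Bigr)^{1/2}\ll X^nH^{-1/2}(\log X)^{J+1}.$$

The proposition follows with any $\eta_1<\min\bigl(c,\ \kappa/(4(n+2)^2)\bigr)$. Since $d\le n$, we can choose $\eta_1$ to depend only on $n$. ∎

## 5. The bilinear estimate

This section follows the standard approach of [FIMR], which needs no conjecture. We include the proof because we allow arbitrary $K$ and $m$.

Fix a weight $g$, and fix integral ideals $\mathfrak A$ representing the ideal classes of $K$. Enlarge the level of $g$ to an integer $Q$ divisible by $m$, by the discriminant of $K$, and by every $\operatorname{Nm}\mathfrak A$. We may assume that $g(\alpha)=0$ unless $\alpha$ is coprime to $Q$. This changes $\operatorname{spin}_g(\mathfrak p)$ for only finitely many primes $\mathfrak p$.

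**Proposition 7.** *Fix an integer $l\ge1$ and $\varepsilon>0$. Let $M_1,M_2\ge1$ satisfy $M_1^l\ge M_2^{3n}$. If $|a_{\mathfrak a}|,|b_{\mathfrak b}|\le1$, then*
$$\sum_{\operatorname{Nm}\mathfrak a\le M_1}\ \sum_{\operatorname{Nm}\mathfrak b\le M_2}a_{\mathfrak a}b_{\mathfrak b}\operatorname{spin}_g(\mathfrak{ab})\ll(M_1M_2)^{1+\varepsilon}M_2^{-1/(2l)}.$$

*Proof.* We may restrict to ideals coprime to $Q$. After splitting into ideal classes, we may assume that, for a fixed $\mathfrak A$,
$$\mathfrak{aA}=(\beta_{\mathfrak a}),\qquad\mathfrak b\mathfrak A^{-1}=(\nu_{\mathfrak b}),\qquad|\beta_{\mathfrak a}|\ll M_1^{1/n}.$$
Then $\operatorname{spin}_g(\mathfrak{ab})$ is the mean of $g(\alpha)[\alpha]$ over $\alpha=u\beta_{\mathfrak a}\nu_{\mathfrak b}$, where $u$ runs through a fixed finite set of units. We treat each $u$ separately and absorb it into $\nu_{\mathfrak b}$.

Let $\Sigma$ be the set of places dividing $Q\infty$. It is stable under $\sigma$. The valuations of $\beta=\beta_{\mathfrak a}$ and $\nu=\nu_{\mathfrak b}$ at the finite places of $\Sigma$ are fixed. So these elements lie in finitely many cosets of any given open subgroup of $\prod_{v\in\Sigma}K_v^\times$. After splitting into cosets of a small enough subgroup, we may assume that $g(\beta\nu)$ and $\rho_\Sigma(\sigma\nu,\beta)$ are constant.

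Multiplicativity and (2) give
$$[\beta\nu]=\left(\frac{\sigma\beta}\beta\right)_\Sigma\left(\frac{\sigma\nu}\nu\right)_\Sigma\rho_\Sigma(\sigma\nu,\beta)\ \Xi_{\mathfrak b}(\beta),\qquad\Xi_{\mathfrak b}(\beta)=\left(\frac{\sigma\beta}{\mathfrak b}\right)\left(\frac\beta{\sigma\mathfrak b}\right).$$
Absorb the first two factors into the coefficients. It remains to bound
$$S=\sum_{\mathfrak b}\Bigl|\sum_{\mathfrak a}a_{\mathfrak a}\Xi_{\mathfrak b}(\beta_{\mathfrak a})\Bigr|.$$

The function $\Xi_{\mathfrak b}$ is completely multiplicative on $\mathcal O$. Hölder's inequality therefore gives
$$S^l\ll M_2^{l-1}\Bigl|\sum_{|\beta|\le Z}a'(\beta)\sum_{\mathfrak b}c_{\mathfrak b}\,\Xi_{\mathfrak b}(\beta)\Bigr|.$$
Here $|c_{\mathfrak b}|=1$ and $Z\asymp M_1^{l/n}$. The coefficient $a'(\beta)$ is a sum over representations $\beta=\beta_{\mathfrak a_1}\cdots\beta_{\mathfrak a_l}$, so it is $O(M_1^\varepsilon)$ by the divisor bound. By Cauchy–Schwarz,
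$$S^l\ll M_2^{l-1}M_1^{l/2+\varepsilon}\Bigl(\sum_{\mathfrak b,\mathfrak b'}\Bigl|\sum_{|\beta|\le Z}\Xi_{\mathfrak b}(\beta)\overline{\Xi_{\mathfrak b'}(\beta)}\Bigr|\Bigr)^{1/2}.\tag{7}$$

The innermost summand is periodic modulo $q=\operatorname{Nm}(\mathfrak{bb}')\le M_2^2$. Suppose that some rational prime divides $q$ exactly once. Let $\mathfrak p$ be the prime above it that divides $\mathfrak{bb}'$. It is unramified and of degree one, so its stabilizer in $\langle\sigma\rangle$ is trivial. As $\sigma^2\ne1$, we get $\sigma\mathfrak p\ne\sigma^{-1}\mathfrak p$.

The component of the summand at $\sigma\mathfrak p$ is thus a nontrivial character. Hence its complete sum modulo $q$ vanishes. Tiling the box by cubes of side $q$ bounds the inner sum in (7) by $O(qZ^{n-1})=O(M_1^l/M_2)$.

For the remaining pairs, $q$ is squarefull. There are $O(M_2^{1+\varepsilon})$ such pairs, and each contributes $O(M_1^l)$. The double sum in (7) is therefore $O(M_1^lM_2^{1+\varepsilon})$. Hence $S^l\ll M_1^{l+\varepsilon}M_2^{l-1/2+\varepsilon}$. ∎

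## 6. Proof of Theorem B

Keep $g$ and $Q$ as in §5. The group $U$ has a fundamental domain in $(K\otimes\mathbf R)^\times$ that is a cone, and whose part $\mathcal F$ of norm at most $1$ satisfies the hypotheses of Proposition 2 [La, VI.3]. For a nonzero ideal $\mathfrak e$,
$$\sum_{\operatorname{Nm}\mathfrak a\le y,\ \mathfrak e\mid\mathfrak a}\operatorname{spin}_g(\mathfrak a)=\frac1{[\mathcal O^\times:U]}\sum_{\alpha\in\mathcal O\cap y^{1/n}\mathcal F}\mathbf 1_{\mathfrak e}(\alpha)g(\alpha)[\alpha].\tag{8}$$
The function $\mathbf 1_{\mathfrak e}\,g$ is a weight of level $Q\operatorname{Nm}\mathfrak e$.

Put $\theta=\eta_1/(4n)$ and $z=x^\theta$. For $y\le x$ and $\operatorname{Nm}\mathfrak e\le z^2$, the sum (8) is $O(x^{1-\eta_1/n})$. This is trivial if $y\le x^{1/2}$. Otherwise it follows from Proposition 2, since $Qz^2\le y^{1/(4n)}$ for large $x$.

Now apply Vaughan's identity for ideals,
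$$\Lambda=\Lambda_{\le z}+\mu_{\le z}*\log\operatorname{Nm}-\mu_{\le z}*\Lambda_{\le z}*1+\mu_{>z}*(\Lambda_{>z}*1),$$
to $\sum_{\operatorname{Nm}\mathfrak a\le x}\Lambda(\mathfrak a)\operatorname{spin}_g(\mathfrak a)$. The subscripts restrict the norm.

The first term contributes $O(z)$. By the bound for (8) and partial summation, the next two terms contribute
$$\ll z^2x^{1-\eta_1/n}\log x=x^{1-2\theta}\log x.$$

The last term is a bilinear sum over $\operatorname{Nm}\mathfrak a,\operatorname{Nm}\mathfrak b>z$, with coefficients $O(\log x)$. Split it into dyadic ranges, with $z\le M_1,M_2\le x$ and $M_1M_2\ll x$. Remove the condition $\operatorname{Nm}(\mathfrak{ab})\le x$ by Perron's formula, at the cost of a factor $O(\log x)$. Proposition 7 applies with $l=\lceil3n/\theta\rceil$, and bounds this term by $O(x^{1-\theta/(2l)+\varepsilon})$.

Finally, discard the proper prime powers and apply partial summation. This proves Theorem B with $\eta=\theta/(3l)$. ∎

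## 7. Proof of Theorem A

Let $p\in\{5,7\}$, let $K=\mathbf Q(\zeta)$ with $\zeta=e(1/p)$, and let $m=p$. The field $K$ has class number one. Let $\sigma_c$ be the automorphism $\zeta\mapsto\zeta^c$.

For a prime $N\equiv1\pmod p$, put $M=(N-1)/p$, which is even. Following [SS], put
$$S_i=\prod_{k=1}^{p-1}\bigl((kM)!\bigr)^{k^i}.$$
Let $\mathfrak n=(\pi)$ be a prime of $K$ above $N$, with any generator $\pi$, and let $\chi=(\,\cdot\,/\mathfrak n)$. Write $A\approx A'$ if $A/A'$ is a $p$th root of unity depending only on $\pi\bmod p^3$.

**Lemma 8.** *We have*
$$\chi(S_1)\approx\left(\frac{\sigma_2\pi}\pi\right)^4\quad\text{if }p=5,\qquad\qquad\chi(S_3)\approx\left(\frac{\sigma_3\pi}\pi\right)^2\quad\text{if }p=7.$$

*Proof.* *Step 1: binomial coefficients.* Put $x_k=\chi((kM)!)$. Wilson's theorem gives $x_kx_{p-k}=1$. Hence
$$\begin{aligned}p=5:&\quad\chi(S_1)=x_1^2x_2^{-1}=\chi\left(\tbinom{2M}M\right)^{-1},\\ p=7:&\quad\chi(S_3)=(x_1x_2x_3^{-1})^2=\chi\left(\tbinom{3M}M\right)^{-2}.\end{aligned}\tag{9}$$

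*Step 2: Jacobi sums.* We recall some classical facts. For $1\le a,b\le p-1$ with $a+b\ne p$, let
$$\mathcal J_{a,b}=\sum_{x\in\mathbf F_N\setminus\{0,1\}}\chi^{-a}(x)\chi^{-b}(1-x).$$
Then $\mathcal J_{a,b}\overline{\mathcal J_{a,b}}=N$, and $\sigma_c\mathcal J_{a,b}=\mathcal J_{ca,cb}$ with indices taken modulo $p$. Summing $(\chi^{-a}(x)-1)(\chi^{-b}(1-x)-1)$ over $x\ne0,1$ shows that
$$\mathcal J_{a,b}\equiv-1\pmod{(1-\zeta)^2}.\tag{10}$$

Modulo $\mathfrak n$ we have $\chi^{-a}(x)\equiv x^{(p-a)M}$. The binomial theorem then gives
$$\mathcal J_{a,b}\equiv-\binom{(p-b)M}{aM}\pmod{\mathfrak n}.$$
The right side is zero if $a+b>p$. If $a+b<p$, it is congruent to $-\binom{(a+b)M}{aM}$, which is nonzero modulo $N$.

Let $\mathcal J=\mathcal J_{1,1}$ if $p=5$, and $\mathcal J=\mathcal J_{1,2}$ if $p=7$. Then $-\mathcal J$ is congruent modulo $\mathfrak n$ to the binomial coefficient in (9). Applying the congruence above to every conjugate of $\mathcal J$ determines its prime factors:
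$$\mathcal J=\epsilon\cdot\bar\pi\cdot\sigma_2\pi\quad(p=5),\qquad\mathcal J=\epsilon\cdot\bar\pi\cdot\sigma_3\pi\cdot\sigma_5\pi\quad(p=7).\tag{11}$$
Here $\epsilon$ is a unit with $\epsilon\bar\epsilon=1$, so it is a root of unity. The roots of unity in $K$ are distinct modulo $(1-\zeta)^2$. By (10), $\epsilon$ is therefore determined by $\pi\bmod p$.

*Step 3: reciprocity.* By (2), $(\epsilon/\pi)\approx1$. Complex conjugation gives $(\pi/\bar\pi)=(\bar\pi/\pi)^{-1}$, while (2) gives $(\pi/\bar\pi)\approx(\bar\pi/\pi)$. Since $p$ is odd, it follows that $(\bar\pi/\pi)\approx1$.

For $p=5$, (11) now gives $\chi(\mathcal J)\approx(\sigma_2\pi/\pi)$.

For $p=7$ we have $\sigma_5=\sigma_3^{-1}$, so
$$\left(\frac{\sigma_5\pi}\pi\right)=\sigma_5\left(\frac\pi{\sigma_3\pi}\right)=\left(\frac\pi{\sigma_3\pi}\right)^5\approx\left(\frac{\sigma_3\pi}\pi\right)^5.$$
Hence $\chi(\mathcal J)\approx(\sigma_3\pi/\pi)^{-1}$. In both cases, (9) completes the proof. ∎

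**Proposition 9.** *Let $S=S_1$ if $p=5$, and $S=S_3$ if $p=7$. Let $E$ be a finite abelian extension of $K$ that is Galois over $\mathbf Q$. Let $\mathcal P_E(x)$ be the set of primes $N\le x$ that split completely in $E$. Then*
$$\#\{N\in\mathcal P_E(x):S\text{ is a }p\text{th power mod }N\}=\frac1p\,\#\mathcal P_E(x)+O_E(x^{1-\eta}).$$

*Proof.* Take $\sigma=\sigma_2$ if $p=5$, and $\sigma=\sigma_3$ if $p=7$. These automorphisms have orders $4$ and $6$.

By class field theory, whether $(\pi)$ splits completely in $E$ depends only on $\pi$ modulo some fixed multiple $Q$ of $p^3$. Fix $1\le j\le p-1$. By Lemma 8, there are a weight $g$ of level $Q$ and an exponent $j'$ prime to $p$ such that
$$\mathbf 1_{N\text{ splits completely in }E}\cdot\chi(S)^j=g(\pi)[\pi]^{j'}.$$
This holds for every generator $\pi$ of every prime $\mathfrak n\nmid Q$ of degree one. The left side does not depend on the generator, so it equals the mean of the right side over generators.

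There are $O(x^{1/2})$ primes of higher degree and norm at most $x$. Theorem B therefore gives
$$\sum_{N\in\mathcal P_E(x)}\ \sum_{\mathfrak n\mid N}\left(\frac S{\mathfrak n}\right)^j\ll x^{1-\eta}.$$
Each $N$ has $p-1$ primes $\mathfrak n$ above it. The proposition follows by orthogonality of characters of the group of $p$th roots of unity. ∎

*Proof of Theorem A.* Let $p=5$. By [SS, §5.2], $C_N$ is a fifth power modulo $N$ if and only if $S_1$ is. Apply Proposition 9 with $E=K$. Together with Merel's criterion, this proves part 2. Together with (1), it shows that $r_5(N)\ge2$ has density $1/5$.

Next let $\varphi=(\sqrt5-1)/2$ and $E=K(\varphi^{1/5})$. The conjugate of $\varphi$ is $-1/\varphi$, so $E$ is Galois over $\mathbf Q$. As $\varphi$ is a fundamental unit of $\mathbf Q(\sqrt5)$, it is not a fifth power in that field, nor in its quadratic extension $K$. Hence $[E:K]=5$.

A prime $N\equiv1\pmod5$ splits completely in $E$ exactly when $\varphi$ is a fifth power modulo $N$. By the Chebotarev density theorem, these primes have relative density $1/5$. By Proposition 9 and (1), $r_5(N)=3$ has density $1/25$. This proves part 1.

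Now let $p=7$. By [SS, Theorem 5.1.1], $H^1_\Sigma(\mathbf F_7(-3))\ne0$ if and only if $S_3$ is a seventh power modulo $N$. By [SS, §5.3], $H^1_\Sigma(\mathbf F_7(-2))\ne0$ if and only if, in addition, $N$ splits completely in a certain fixed extension $E/K$. This extension is cyclic of degree $7$ and is Galois over $\mathbf Q$. Proposition 9 and Chebotarev's theorem give the densities $1/7$ and $1/49$.

Finally, by [SS, §6.3], $H^1_\Sigma(\mathbf F_7(-3))\ne0$ implies $r_7(N)\ge2$. This proves part 3. ∎

For comparison, [SS, Table 1] covers the $317{,}587$ primes $N\equiv1\pmod5$ up to $2\cdot10^7$. The observed proportions with $r_5(N)=1,2,3$ are $79.74\%$, $16.25\%$ and $4.01\%$. The limits given by Theorem A are $80\%$, $16\%$ and $4\%$.
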